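\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nn}{\mathfrak n}
\newcommand{\K}{\mathcal K}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Quasi-isometries determine completely solvable Lie groups modulo the hypercenter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that quasi-isometric completely solvable Lie groups become isomorphic after dividing by their hypercenters. There is no hypothesis on the rank, the nilradical or the modular function. Consequently, Cornulier's conjecture on the quasi-isometric classification of Lie groups holds for every completely solvable group with trivial center, and the roots of any completely solvable group are quasi-isometry invariants.
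\end{abstract}

\tableofcontents

\section{Introduction}
A \emph{quasi-isometry} is a map of metric spaces that has coarsely dense image and preserves distances up to fixed multiplicative and additive errors. A connected, simply connected solvable Lie group is \emph{completely solvable} if its adjoint representation has only real eigenvalues. Every connected Lie group and every polycyclic group is quasi-isometric to such a group \cite{Co1}. Cornulier conjectured that quasi-isometric completely solvable groups are isomorphic \cite[Conjecture 19.113]{Co2}.

Write $Z_\infty(G)$ for the hypercenter of $G$, the last term of its upper central series. Our main result is the following.

\medskip\noindent\textit{Theorem \ref{main}. If completely solvable Lie groups $G$ and $G'$ are quasi-isometric, then $G/Z_\infty(G)$ and $G'/Z_\infty(G')$ are isomorphic.}

\medskip Quasi-isometric completely solvable groups have equal dimension, and dividing by the hypercenter does not change the roots. Hence:

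\begin{corollary}
If $G$ is completely solvable with trivial center, then every completely solvable group quasi-isometric to $G$ is isomorphic to $G$.
\end{corollary}

\begin{corollary}
The roots of a completely solvable group, counted with multiplicity and taken up to a linear isomorphism of their span, are a quasi-isometry invariant.
\end{corollary}

The first corollary covers $N\rtimes\R^n$ for every simply connected nilpotent $N$ and every faithful action with real, non-zero weights. In particular it covers all purely real Heintze groups. The theorem says nothing about the hypercenter itself, so it does not address the nilpotent case of the conjecture.

Earlier classification results concern particular families. These include symmetric spaces \cite{KL}, various Heintze groups \cite{Pa,Xie}, groups of Sol type \cite{EFW,Fe}, and some non-unimodular groups of higher rank \cite{BR,GP}. Peng \cite{Pe} treated the non-degenerate, unimodular, split abelian-by-abelian groups, by showing that their quasi-isometries preserve height. Recently it was shown in \cite{OA} that self quasi-isometries of any \emph{unimodular} completely solvable group preserve height, and that virtual polycyclicity is therefore a quasi-isometry invariant.

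Without unimodularity, quasi-isometries need not preserve height. Examples come from rotations of symmetric spaces, rotations in $\R^2\rtimes SL_2(\R)$, and singular quasisymmetric maps of the line. So we do not try to describe all quasi-isometries. We improve a given one until it becomes an isomorphism.

\subsection{Proof outline}
In Section 3 we put an invariant measure on a compact space of quasi-isometries. This gives a linear \emph{drift} and a measurable boundary map. The boundary map is equivariant under the normal subgroup $K$ responsible for the commutators between different root directions. The main difficulty is to make this map continuous.

Section 4 treats the roots that occur in a positive linear relation. A topological argument shows that the drift cannot expand them. A volume count then shows that typical flats have affine height functions, with exponentially small exceptions. This gives estimates that hold uniformly after conditioning on the $K$-orbit. Section 5 treats the other roots and produces a boundary homeomorphism whose translates form a compact family. In Section 6 we make it equivariant one direction at a time, by alternately differentiating and averaging.

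\head{Sources of the methods} Invariant measures on spaces of quasi-isometries go back to Shalom \cite{Sh}, and the study of typical flats in boxes to \cite{EFW,Pe}. We take from \cite{OA} the use of stationary slopes, and the idea of excluding folds by counting endpoints in a bracket-generated box, even after restricting to a set of subexponential density. No theorem of \cite{OA} is used. Lemma \ref{shear} is a shearing argument in the style of Mautner and Ratner. Step 1 of Proposition \ref{heights} is the length--volume argument used by Pansu \cite{Pa}. Starting from the lowest root, as in Lemma \ref{line}, is familiar from \cite{Xie,LX}.

\section{Preliminaries}
\subsection{Geometry of completely solvable groups}
\head{Roots and rays} Let $G$ be completely solvable, $\dd$ a Cartan subalgebra and $D=\exp\dd$. Write $\g=\dd\oplus\bigoplus_\lambda\g_\lambda$ for the decomposition into generalized weight spaces. The non-zero weights $\lambda$ are the \emph{roots}, and they extend to homomorphisms $G\to\R$. The \emph{height} $\pi:G\to W$ is the quotient by their common kernel, which is the nilradical.

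A \emph{ray} is a set $\alpha=\R_{>0}\lambda$. We also write $\alpha$ for a fixed element of it. Put $U_\alpha=\exp\bigoplus_{\lambda\in\alpha}\g_\lambda$, and let $s_\alpha$ be the sum of the roots in $\alpha$, with multiplicity. The \emph{root groups} $U_\alpha$ generate a nilpotent normal subgroup $E$, and $G=ED$.

We write $|g|$ for the distance to $1$ in a left invariant Riemannian metric, $|d|_D$ for the intrinsic length in $D$, and $\|n\|$ for the norm of $\log n$. The following facts are standard; see \cite{Os,Co1}.

\begin{itemize}
\item[(F1)] For any order of the rays, multiplication $\prod U_\alpha\times D\to G$ is a diffeomorphism. Thus $\bigoplus\g_\lambda$ gives coordinates on $G/D$, in which $D$ acts linearly and $E$ polynomially. The kernel of the action on $G/D$ is $Z_\infty(G)$.
\item[(F2)] On $\g_\lambda$, $\Ad d$ is $e^{\lambda(d)}$ times a unipotent map of norm polynomial in $|d|_D$. For $n\in E$ we have $1+|n|\asymp\log(2+\|n\|)$, and $n$ is a product of boundedly many elements of root groups, of size polynomial in $\|n\|$.
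\item[(F3)] A path of length $t\ge1$ from $1$ ends at a point $nd$, where $|d|_D=O(t)$ and $n$ is a product of $O(t)$ elements of root groups. Their $\g_\lambda$-components are at most $Ct^Ce^{\max\lambda}$, the maximum being taken along the path.
\item[(F4)] Let $b\in\dd$. If $g$ lies in the group generated by $D$ and the $U_\alpha$ with $\alpha(b)\ge0$, then $d(g\exp tb,\exp tb)=o(t)$. In a nilpotent group, a Lipschitz ray whose abelianization is $tb+o(t)$ is $o(t)$-close to $\exp tb$.
\end{itemize}

Let $o$ be the base point of $G/D$. The sets $gU_\alpha o$ are called \emph{$\alpha$-leaves}. We will use freely that an injective homomorphism from a completely solvable group to a completely solvable or real triangular group is a closed embedding.

\head{Primitive rays} Let $M_\alpha$ be the normal closure of the $U_\beta$ with $\beta\ne\alpha$, and let $\bar U_\alpha=E/M_\alpha=G/M_\alpha D$. The ray $\alpha$ is \emph{primitive} if $\bar U_\alpha\ne1$, that is, if it occurs in $E/[E,E]$. The primitive root groups generate $E$. Put
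\[ K=\bigcap_\alpha M_\alpha,\qquad\text{so that}\qquad E/K=\prod_\alpha\bar U_\alpha . \]
For each primitive $\alpha$ we fix a root $\lambda\in\alpha$ and a non-zero function $\psi:G\to\R$ vanishing on $M_\alpha D$ with $\psi(g_1g_2)=\psi(g_1)+e^{\lambda(g_1)}\psi(g_2)$. We call $\psi$ the \emph{affine coordinate} of $\alpha$ and $\lambda$ its weight.

\head{Balanced and pointed rays} Let $V$ be the largest linear subspace in the convex cone spanned by the roots. Roots and rays in $V$ are \emph{balanced}, and the others are \emph{pointed}. The primitive balanced rays positively span $V$. Fix $a\in\dd$ on which the balanced roots vanish and the pointed roots are positive. Let $\pi_0:G\to V^*$ be the balanced part of the height.

\subsection{Notation and three lemmas}
From now on $G$ and $G'$ are quasi-isometric, and primes mark the objects attached to $G'$. Their roles can be exchanged. So whenever we prove an inequality between a numerical invariant of $G$ and the same invariant of $G'$, equality follows \emph{by symmetry}.

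\begin{lemma}[Kostant, Rosenlicht \cite{Ro}]\label{closed}
The orbits of a real unipotent algebraic group $P$ acting polynomially on $\R^m$ are closed subvarieties isomorphic to $P/\mathrm{Stab}$. In particular, each $w\in Pv$ equals $pv$ for some $p$ with $\|p\|\le C(1+\|w\|)^C$.
\end{lemma}

\begin{lemma}[see \cite{DK}]\label{packing}
If there is a coarse embedding between uniformly contractible manifolds of bounded geometry, the dimension of the source is at most that of the target. If the dimensions agree, the embedding is coarsely onto.
\end{lemma}

\begin{lemma}\label{shear}
Let $\delta$ be a continuous map from a simply connected nilpotent Lie group $P$ to a metric space, right invariant under a one-parameter subgroup $y^t$. Suppose that $\delta(gy^{t_n}\epsilon_n)\to\delta(g)$ for all $g$, whenever $\|\epsilon_n\|=O(1/n)$ and $|t_n|\le n^{O(1)}$. Then $\delta$ is invariant under the normal closure of $\{y^t\}$.
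\end{lemma}
\begin{proof}
Let $S$ be the identity component of the right stabilizer of $\delta$. Suppose $y^t$ moves a point $\exp(X)S$ of $P/S$. The map $(t,s)\mapsto y^t\exp(sX)S$ is polynomial and depends on $t$. So for $s=1/n$ it reaches the boundary of any fixed small neighborhood of the base point at a time $t_n\le n^{O(1)}$. A limit $zS$ of these points satisfies $\delta(gz)=\delta(g)$ for all $g$. This is impossible, since $S$ is open in the stabilizer. So $y^t$ acts trivially on $P/S$.
\end{proof}

\section{Drifts and boundary maps}
Every quasi-isometry $G\to G'$ is at bounded distance from a Lipschitz one. Let $X$ be the space of Lipschitz quasi-isometries $x:G\to G'$ with $x(1)=1$ and with fixed, sufficiently large constants. It is compact, and $G$ acts on it on the right by the rule $x(g_1g_2)=x(g_1)\,(xg_1)(g_2)$. Since $G$ is amenable there is an ergodic invariant probability measure $\mu$. By Mautner's lemma, $D$ acts ergodically.

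\subsection{The drift}
\begin{lemma}\label{drift}
There is an isomorphism $\chi:G_{ab}\to G'_{ab}$ such that $x(g)_{ab}=\chi(g)+o(|g|)$ in $L^1(\mu)$.
\end{lemma}
\begin{proof}
The map $\chi(g)=\int x(g)_{ab}\,d\mu$ is a homomorphism. For $b\in\dd$ the Birkhoff limit of $x(\exp tb)_{ab}/t$ is $D$-invariant by (F4), so it equals $\chi(b)$. By (F2) and (F3), any $g$ is a product of boundedly many factors, each bounded or of the form $\exp tb$ with $b$ in a fixed basis and $t=O(|g|)$. This gives the estimate.

If $\chi(b)=0$, then $|x(\exp tb)|=o(t)$ by (F2)--(F4), so $b\in[\g,\g]$. Thus $\chi$ is injective, and it is onto by symmetry.
\end{proof}

We call $\chi$ the \emph{drift} of $\mu$. Say $b\in\dd$ is \emph{generic} if no root of $G$ vanishes on $b$ and no root of $G'$ vanishes on $\chi b$. Given such a $b$, put $c=\exp b$. Fix a small $\kappa>0$, and $\eps>0$ small compared with $\kappa$. Let $N(x)\ge1$ be the least number such that
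\begin{equation}\label{hyp}
\pm\big(\lambda'(x(c^j))-\lambda'(x(c^i))\big)\ge\kappa(j-i)-N(x)-\eps(|i|+|j|)
\end{equation}
for all integers $i\le j$ and all roots $\lambda'$, the sign being that of $\lambda'(\chi b)$. It is finite almost everywhere, and $N(xc^j)\le N(x)+2\eps|j|$.

\begin{lemma}\label{section}
There is a unique measurable $\xi:X\to G'/D'$ with $\xi(x)=x(d)\xi(xd)$ for $d\in D$. Its coordinates are at most $e^{CN(x)}$.
\end{lemma}
\begin{proof}
First solve the equation for $d=c$ only. A flag of ideals of $\g'$ presents $G'/D'$ as a tower of affine line bundles. At each stage the new coordinate $t$ must satisfy $t(x)=e^{\lambda'(x(c))}t(xc)+P(x)$, where $P(x)$ is polynomially bounded in the earlier coordinates of $\xi(xc)$. Iterate forwards or backwards, according to the sign of $\lambda'(\chi b)$. By (\ref{hyp}) the resulting series converges and obeys the bound. The difference of two solutions is zero, by recurrence.

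Now suppose $\xi$ is the unique equivariant section for a subgroup of $D$, and $d$ normalizes that subgroup. Then $x\mapsto x(d)\xi(xd)$ is another such section, so it equals $\xi$. As $D$ is nilpotent, $\langle c\rangle$ is subnormal in it, and the lemma follows.
\end{proof}

Extend $\xi$ to a Borel map on all of $X$. The \emph{boundary map} of $x$ is
\[ \Phi_x(g)=x(g)\xi(xg)\in G'/D',\qquad\text{so that}\quad\Phi_x(g_1g_2)=x(g_1)\Phi_{xg_1}(g_2). \]
Lift $\xi$ to $\prod U'_{\alpha'}$ by (F1), and put $\sigma(x,g)=\xi(x)^{-1}x(g)\xi(xg)$. This cocycle is continuous in probability, and it sends $D$ into $D'$. Lemma \ref{section} gives $|\xi(xc^j)|=o(j)$. Using a generic basis of $\dd$, we get, in probability,
\begin{equation}\label{tame}
\sigma(x,d)_{ab}=\chi(d)+o(|d|_D),\qquad \log(1+|\sigma(x,d)|_{D'})=o(|d|_D).
\end{equation}

\begin{lemma}\label{rays}
The drift induces an isomorphism $W\to W'$ and a bijection $\alpha\mapsto\alpha'$ of rays. For $u\in U_\alpha$ we have $\sigma(x,u)\in\varphi_x(u)D'$ with $\varphi_x(u)\in U'_{\alpha'}$, and $\varphi_x(u)\ne1$ almost surely if $u\ne1$. Moreover $s'_{\alpha'}\circ\chi=\Lambda_\alpha s_\alpha$ with $\Lambda_\alpha\ge1$.
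\end{lemma}
\begin{proof}
Let $b$ be generic with $\alpha(b)>0$, and write $c^t=\exp tb$. Then $\sigma(x,u)o=\sigma(x,c^t)\sigma(xc^t,c^{-t}uc^t)o$, and $c^{-t}uc^t\to1$. By (\ref{tame}), the coordinates of $\sigma(x,u)o$ with $\lambda'(\chi b)<0$ vanish. Varying $b$, only those with $\lambda'\chi\in\alpha$ survive.

If they all vanish, then by (\ref{tame}) and (F4) the points $x(c^{-t})$ and $x(uc^{-t})$ are $o(t)$-close. This forces $u=1$. So $\chi$ maps rays injectively to rays, and bijectively by symmetry.

For the last claim, let $A\subset U_\alpha$ be bounded. Suppose that for $u\in A$ we have $\sigma(x,uc^{-t})=\varphi_x(u)d'$, where
\begin{equation}\label{count}
|\xi(x)|,\quad|\xi(xuc^{-t})|,\quad\log|d'|_{D'},\quad|\alpha'(d')+t\alpha'(\chi b)|\ \le\ \eps t .
\end{equation}
The set $Ac^{-t}$ contains $\gtrsim|A|e^{ts_\alpha(b)}$ separated points, and so does its image under $x$. Call a \emph{cell} a translate of the unit ball of $U'_{\alpha'}$ conjugated by $\exp(-tb')$, where $b'\in\dd'$ lifts $\chi b$. At most $e^{C\eps t}$ of the separated points have $\varphi_x(u)$ in a given cell. Hence
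\begin{equation}\label{cells}
\text{covering }\varphi_x(A)\text{ requires }\gtrsim|A|e^{t(s_\alpha(b)-C\eps)}\text{ cells.}
\end{equation}
For large $t$ and most $x$ we can take for $A$ half of the unit ball, with $\varphi_x(A)$ in a fixed compact set. That set is covered by $e^{ts'_{\alpha'}(\chi b)+o(t)}$ cells, so $\Lambda_\alpha\ge1$.
\end{proof}

\subsection{Commutators do not change the boundary map}
\begin{proposition}\label{indep}
\begin{itemize}
\item[(i)] The image of $\Phi_x(g)$ in $\bar U'_{\alpha'}$ is almost surely unchanged when $g$ is multiplied by an element of $M_\alpha$.
\item[(ii)] For $k\in K$ there is a measurable $e:X\to E'$ with $\Phi_x(kg)=e(x)\Phi_x(g)$ almost surely, for every $g$.
\end{itemize}
\end{proposition}
\begin{proof}
Conjugating to unit size and using (\ref{tame}) gives two estimates, in probability. If $u\in U_\beta$ has size $n^{O(1)}$, the $D'$-factor of $\sigma(x,u)$ and its inverse have adjoint norm $n^{o(1)}$. If $u$ has size $O(1/n)$, then $\|\varphi_x(u)\|\le n^{-\kappa}$ for a fixed $\kappa>0$. So for $y_n\in U_\beta$ of size $n^{O(1)}$ and $\epsilon_n\in E$ of size $O(1/n)$,
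\begin{equation}\label{dev}
\sigma(x,y_n\epsilon_n)o=\varphi_x(y_n)\,\epsilon_n'\,o,\qquad\epsilon'_n\to1\text{ in }E'.
\end{equation}
Regard the function in (i) as a map from $E$ to a space of random variables, with convergence in probability. It is right invariant under $U_\beta$ for $\beta\ne\alpha$. By (\ref{dev}), Lemma \ref{shear} applies and gives (i).

We prove (ii) modulo the successive terms of a flag of normal subgroups of $G'$ in $E'$. Dividing by the next term, we may assume that it holds modulo a one-dimensional normal subgroup $J$, which is central in $E'$. If $J\subset D'$ we are done. Otherwise $J\subset U'_{\alpha'}$ for some $\alpha$, and
\[ \Phi_x(kg)=e\,\delta(g)\,\Phi_x(g),\qquad\delta(g)\in J . \]
Both boundary maps send $\beta$-leaves into $\beta'$-leaves. So $\delta$ is right invariant under $U_\beta$ for $\beta\ne\alpha$. Apply (\ref{dev}) at $xg$ and at $xkg$. After conjugation by a fixed element of $D'$, the two large factors agree modulo $J$, so they are equal. They also commute with $J$. Therefore $\delta(gy_n\epsilon_n)\to\delta(g)$, and by Lemma \ref{shear}, $\delta$ is invariant under $M_\alpha\supset K$. It follows that
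\[ \Phi_x(k^ng)=e^n\delta(g)^n\Phi_x(g). \]

On the other hand, $k^n$ is a bounded product of elements of root groups of size $n^{O(1)}$. So $\sigma(x,k^n)\in E'd_n'$ with $\|\Ad d'_n\|=n^{o(1)}$. Fix $g_1,\dots,g_m$. Almost surely, along a subsequence, the $E'$-orbit of the tuple $(\delta(g_i)^n\Phi_x(g_i))_i$ contains a point of size $n^{o(1)}$.

Let $E'\times\R$ act on such tuples, with $t\in\R$ acting by $(\delta(g_i)^t)_i$. By Lemma \ref{closed}, the stabilizer of $(\Phi_x(g_i))_i$ must project onto $\R$. So some $e_1\in E'$ satisfies $\delta(g_i)\Phi_x(g_i)=e_1\Phi_x(g_i)$ for all $i$. The possible $e_1$ form a coset of a connected group. These cosets stabilize as the $g_i$ run through a dense sequence, which proves (ii).
\end{proof}

\section{Aligning the balanced heights}
\subsection{Drifts are isometries}
\begin{proposition}\label{isom}
There are Euclidean norms on $V$ and $V'$ for which the drift of every ergodic measure, on quasi-isometries in either direction, is an isometry. Moreover $s'_{\alpha'}\chi=s_\alpha$ for balanced $\alpha$.
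\end{proposition}

We need a way to build cycles out of finitely many flats.

\begin{lemma}\label{ore}
Let $\Gamma$ be a nilpotent group, $\theta:\Gamma\to\mathbb Z^m$ a homomorphism and $u_1,\dots,u_k\notin\ker\theta$. For each $N$ there is $z\in\bigcap_i\mathbb Z[\Gamma](u_i-1)^N$ with $\theta(z)\ne0$ in $\mathbb Z[\mathbb Z^m]$.
\end{lemma}
\begin{proof}
We induct on the nilpotency class and then on $k$. If $\Gamma$ is abelian, take the product. Otherwise let $z_1$ work for $u_1,\dots,u_{k-1}$. The conjugates $\gamma u_k\gamma^{-1}$, for $\gamma$ in the support of $z_1$, lie in $\langle u_k\rangle[\Gamma,\Gamma]$, which has smaller class. Let $z_2$ work for them. Then $z=z_2z_1$ works, as $\mathbb Z[\mathbb Z^m]$ is a domain.
\end{proof}

\begin{lemma}\label{noexp}
There is a constant $\Lambda_0$, depending only on $G$, with the following property. If the drift of an ergodic measure on self quasi-isometries of $G$ fixes every ray, then its eigenvalues on $V$ are at most $\Lambda_0$.
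\end{lemma}
\begin{proof}
Every balanced root is an eigenvector. Let $V_1\subset V$ be an eigenspace with eigenvalue $\Lambda>1$. It is positively spanned by its roots. Let $E_1$ be generated by their root groups and put $G_1=E_1D$. These root groups embed in the quotient $\hat G$ of $G$ by the normal closure of all other root groups. We view each $x$ as a map $G_1\to\hat G$. Both groups have a height map $\pi_1$ onto $V_1^*$. The constants $C_i,c_i$ below depend only on $G$, and $T\to\infty$.

Choose root vectors $X_1,\dots,X_m$, with roots $\lambda_i$, that form a basis of the abelianization of $E_1$. Choose a subspace of $\dd$ mapped isomorphically to $V_1^*$. Normalize a Euclidean norm on it so that $\max_i\lambda_i\ge3$ on the boundary of the unit disc $\Delta$.

Let $\Gamma$ be free nilpotent of the same class as $E$, with generators $u_i$ and abelianization $\theta$. Let $\gamma\mapsto\gamma_T$ be the homomorphism sending $u_i$ to $\exp(e^TX_i)$. In the coordinates (F1) on $G_1$, let $\Omega$ be the convex set where all coordinates are less than $e^{C_1T}$ and $\|\pi_1\|<C_1T$. For suitable $C_1$, it contains the unit neighborhood of any given disc $\gamma_T\exp(T\Delta)$ once $T$ is large. Its metric is $e^{C_2T}$-bilipschitz to the Euclidean one, and its volume is at most $e^{C_2T}$.

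Take $z=\sum z_\gamma\gamma$ from Lemma \ref{ore}, with $N$ to be chosen. Let $H$ be a mollification of $\pi_1\circ x$ at unit scale. By Lemma \ref{drift}, with probability tending to $1$, we have $H(\gamma_T\exp Tb)=\Lambda T\pi_1(b)+o(T)$ for all $b\in\Delta$ and all $\gamma$ in the support of $z$.

\head{Claim.} For such $x$, there are $\gamma,\gamma'$ in the support with $\theta(\gamma)\ne\theta(\gamma')$ such that $\gamma_T$ and $\gamma'_T$ lie in one component of $\Omega\cap\{\|H\|<T\}$.

\smallskip Suppose not. Choose $v$ with $\sum_{\theta(\gamma)=v}z_\gamma\ne0$. Take a top degree form of integral $1$ on $V_1^*$, supported in the ball of radius $T/2$. Let $\eta$ be its pullback by $H$ on the components containing some $\gamma_T$ with $\theta(\gamma)=v$, and let $\eta=0$ elsewhere. This form is closed. By degree, its integral over $\gamma_T\exp(T\Delta)$ is $1$ if $\theta(\gamma)=v$, and $0$ otherwise.

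By the Poincar\'e lemma, $\eta=d\omega$ with $|\omega|=O(e^{C_3T})$. Average both forms over small right translations. The integrals are unchanged, and now the derivatives of $\omega$ up to order $N$ are $O(e^{C_3T})$.

Partition $\partial\Delta$ into sets $\partial_i$ on which $\lambda_i\ge3$, and put $f_i(n)=\int_{n\exp(T\partial_i)}\omega$. Replacing $n$ by $n\exp(se^TX_i)$ moves this domain, together with its tangent planes, at speed at most $e^{-T}$. So the $N$-th derivative of $f_i$ in $s$ is at most $e^{(C_3-N)T+o(T)}$. By Stokes' theorem and the choice of $z$,
\[ \Big|\sum_{\theta(\gamma)=v}z_\gamma\Big|=\Big|\sum_i\sum_\gamma z_\gamma f_i(\gamma_T)\Big|\le e^{(C_3-N)T+o(T)} . \]
For $N>C_3$ this is a contradiction, and the claim is proved.

\smallskip The two points are joined by a path of length $O(e^{C_2T})$ on which $\|H\|\le2T$. Put $g=\gamma_T^{-1}\gamma'_T$. By (F3), the coordinates of $(x\gamma_T)(g)$ in $\hat G/\hat D$ are at most $e^{C_4T}$.

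But $\theta(\gamma)\neq\theta(\gamma')$. So for a suitable order in (F1), the first factor $u$ of $g$ has size $\gtrsim e^T$. Write $u=\exp(tb)u_0\exp(-tb)$, with $b$ fixed, $u_0$ on the unit sphere and $t\ge c_1T$. By Lemma \ref{rays} and compactness, $\varphi_x(u_0)$ is bounded away from $1$ in probability, uniformly in $u_0$. By (\ref{tame}), the first coordinate of $\sigma(x\gamma_T,g)$ is at least $e^{c_2\Lambda T}$ with probability tending to $1$. Since $\xi$ is bounded in probability, $\Lambda$ is bounded in terms of $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{isom}]
Let $\mu_1,\mu_2$ be ergodic measures on composable quasi-isometries, with drifts $\chi_1,\chi_2$. The action $(x_1,x_2)g=(x_1g,\,x_2\cdot x_1(g))$ preserves $\mu_1\times\mu_2$, and $x_2\circ x_1$ is equivariant for it. By Lemma \ref{drift}, almost every ergodic component of the resulting measure has drift $\chi_2\chi_1$. So drifts can be composed.

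Suppose a drift from $G$ to $G$ fixes all rays. Its eigenvalues on $V$ are at least $1$ by Lemma \ref{rays}. They are at most $1$ by Lemma \ref{noexp}, applied to its powers. Hence the drifts from $G$ to $G$ act on $V$ as a finite group. Choose an invariant norm, and carry it to $V'$ by one fixed drift. Then all drifts are isometries. Finally $\|s'_{\alpha'}\|\ge\|s_\alpha\|$ for each balanced $\alpha$, and the sums of the two sides over these $\alpha$ agree by symmetry.
\end{proof}

Extend these norms to $W^*$ and $W'^*$. Write $\hat\alpha$ for the unit vector in a ray $\alpha$.

\subsection{Typical flats in a box}
Let $\mathfrak F$ be the free product of the primitive $U_\alpha$ among simply connected nilpotent groups of the same class as $E$. The group $D$ acts on it. Given numbers $w_\alpha\ge0$ and a scale $\rho$, let $p:\mathfrak F\to E$ be the homomorphism that multiplies $\g_\lambda$, $\lambda\in\alpha$, by $e^{\rho w_\alpha\|\lambda\|}$. Let $Q$ be a coordinate ball in $\mathfrak F$ of radius polynomial in $\rho$.

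A random point $y\in X$ is \emph{spread} if its law is at most $\rho^{O(1)}$ times that of $y_0p(n)$, where $y_0$ is some random point and $n\in Q$ is uniform and independent of $y_0$. An \emph{$\alpha$-move} is a random $u\in U_\alpha$ whose law given $y$ is at most $\rho^{O(1)}$ times that of $p(v)$, with $v$ uniform in $U_\alpha\cap Q$. Then $yu$ is spread too.

We use three choices of weights:
\begin{itemize}
\item $w=0$;
\item \emph{round} weights, $w=1$;
\item \emph{balanced} weights, equal to $1$ on balanced rays and $0$ on pointed rays.
\end{itemize}

A statement with errors $o(\rho)$ holds \emph{typically} if, for each $\eps>0$, it holds with errors $\eps\rho$ outside an event of probability $Ce^{-c\rho}$. The constants depend on $\eps$ and the polynomial bounds, but not on $y_0$.

\begin{lemma}\label{LD}
Let $y$ be spread, and let $b\in\dd$ satisfy $\lambda(b)\le w_\alpha\|\lambda\|$ for all roots $\lambda$ in primitive rays $\alpha$. Let $I$ be the convex hull of the vectors $\chi b\in W'$, as $\chi$ runs over the drifts of all ergodic measures on $X$. Then typically, for $0\le s\le t\le\rho$, the difference $\pi'(y(\exp tb))-\pi'(y(\exp sb))$ is within $o(\rho)$ of $(t-s)I$.
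\end{lemma}
\begin{proof}
Put $c=\exp b$. Fix a linear form $\ell$, and let $f(x)=\ell\pi'(x(c))$. Let $P$ be the group generated by $c$ and the $U_\beta$ with $\beta(b)\ne0$. These $U_\beta$ generate a normal subgroup, modulo which $c$ lies in the nilradical. So $P$ is subnormal in $G$.

A measure invariant under a subgroup containing $P$ defines a mean height homomorphism on that subgroup. By (F4), its value at $c$ is unchanged when the measure is translated by an element of the normalizer. Averaging successively along a subnormal chain, we find that $\int f\,d\nu\le\sup_I\ell$ for every $P$-invariant $\nu$. By Hahn--Banach, $f$ is at most $\sup_I\ell+\eps$ plus finitely many terms $F(xg)-F(x)$. Here $F$ is continuous, and $g$ is $c$ or lies in one of these $U_\beta$.

Sum along the points $yc^j$. The terms with $g=c$ telescope. For $g\in U_\beta$, take Christ's nested cubes with small boundaries \cite{Ch}, for a left invariant quasi-metric on $U_\beta$ in which conjugation by $c$ is a similarity. Index the generations so that the cubes of generation $j$ are comparable to the unit ball conjugated by $c^j$.

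By the hypothesis on $b$, the law of $y$ is at most $\rho^{O(1)}$ times a mixture of laws of points $xu$, with $u$ uniform in one cube of the largest generation in $[0,\rho]$. For large $L$, the function $F(xuc^jg)-F(xuc^j)$ varies by at most $\eps$ on cubes $L$ generations smaller than $j$. Its mean is at most $\eps$ on cubes $L$ generations larger. Split the sum according to $j$ modulo $2L$ and apply Azuma's inequality.
\end{proof}

If a root of $G'$ is negative on $\chi b$ for every drift $\chi$, then it is uniformly negative on $I$, because the set of invariant measures is compact.

For each primitive balanced $\alpha$, fix $b_\alpha\in\dd$ with $\pi_0(b_\alpha)=\hat\alpha$ on which all pointed roots are negative. The \emph{$\alpha$-arm} at $y$ is the path $y(\exp tb_\alpha)$, $0\le t\le\rho$.

\begin{lemma}\label{arms}
Let $y$ be spread for the balanced weights. Then the following hold typically.
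\begin{itemize}
\item[(i)] There is a bijection $\tau_y$ between the primitive balanced rays of $G$ and of $G'$ such that $\pi_0'(y(\exp tb_\alpha))=t\,\widehat{\tau_y\alpha}+o(\rho)$.
\item[(ii)] If $\beta$ is balanced and $u$ is a $\beta$-move, then $\pi_0'(y(u))=o(\rho)$.
\item[(iii)] Let $\alpha$ be balanced, $u$ an $\alpha$-move, and $\psi$ the affine coordinate of $\tau_y\alpha$, with weight $\lambda'$. Then $\log|\psi\Phi_y(u)|\ge\rho\|\lambda'\|-o(\rho)$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $y=xp(n)$ with $x$ fixed and $n$ uniform in $Q$. If a statement fails, then along a sequence of scales it fails, with a fixed $\eps$, on a set of measure $e^{-o(\rho)}$. Call such sets \emph{large}.

By Lemma \ref{LD} and Proposition \ref{isom}, we may assume that along every arm, up to $o(\rho)$, the height $\pi_0'$ is $1$-Lipschitz and the pointed roots are non-positive. By Arzel\`a--Ascoli, every large set has a large subset on which the height functions of the arms are independent of $n$, up to $o(\rho)$. Call such a set \emph{uniform}.

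\head{Pieces.} Let $S$ be uniform, and let $\delta=e^{-o(\rho)}$ be prescribed. Outside a set of measure $\delta$, $S$ is a union of $e^{o(\rho)}$ \emph{pieces}. By this we mean sets in which any two points are joined by a chain of bounded length in $S$, with consecutive points in a coset of some $U_\alpha$.

To see this, choose a dominant product map $U_{\alpha_1}\times\dots\times U_{\alpha_m}\to\mathfrak F$. For $i=m,\dots,1$ in turn, remove the $U_{\alpha_i}$-cosets that meet the remaining set in measure less than $\delta\rho^{-C}$. From each surviving point, a large set of words gives chains in $S$. A dominant polynomial map takes large sets to large sets, by the sublevel estimate for a non-zero minor of its derivative. So the set of endpoints reached from each point is large. A maximal disjoint family of these endpoint sets gives the pieces.

\head{Counting.} The body $p(Q)$ has volume $e^{\rho v+o(\rho)}$ for some number $v$. Let $v'$ be the same number for $G'$. If $A$ is a large subset of a piece, then $x(p(A))$ contains $e^{\rho v-o(\rho)}$ separated points.

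A step of a chain in a balanced direction $\alpha$ is realized by going out along an $\alpha$-arm, moving a distance $O(\log\rho)$, and coming back along another $\alpha$-arm. A pointed step has length $O(\log\rho)$. Normalize so that one point of $x(p(A))$ is the identity. Then all its points have height $o(\rho)$. They are joined by paths of length $O(\rho)$ on which $\lambda'\le\rho\|\lambda'\|+o(\rho)$ for balanced $\lambda'$, and $\lambda'\le o(\rho)$ for pointed $\lambda'$.

Every root vector is a sum of brackets of primitive ones. So by (F3), the $E'$-parts of these points lie in $p'(Q')$ enlarged by a factor $e^{o(\rho)}$. Hence $v\le v'$, and $v=v'$ by symmetry. An exponentially thin slab of the convex body $\log p'(Q')$ has exponentially small relative volume. So for each primitive balanced ray of $G'$, with affine coordinate $\psi$ of weight $\lambda'$,
\begin{equation}\label{osc}
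\psi\text{ oscillates on }x(p(A))\text{ by at least }e^{\rho\|\lambda'\|-o(\rho)}.
\end{equation}

(i) By (\ref{osc}), $\lambda'$ reaches $\rho\|\lambda'\|-o(\rho)$ on some arm. Being $1$-Lipschitz, $\pi_0'$ then moves along that arm at unit speed in the direction of $\lambda'$. Different rays need different arms. By symmetry the two groups have equally many primitive balanced rays, so all the arms are used.

(ii) The $\beta$-arms at $y$ and $yu$ end near each other, so it suffices to show $\tau_y\beta=\tau_{yu}\beta$. Otherwise there is a large subset $A$ of one piece whose points are joined by $\beta$-moves to points of a second piece, where the direction of the $\beta$-arm is different. Let $\psi,\lambda'$ belong to the second direction, and let $h=\lambda'(\widehat{\tau_y\beta})<\|\lambda'\|$.

On the second piece, $\lambda'$ equals $\rho(h-\|\lambda'\|)+o(\rho)$. So $\lambda'\le\rho h+o(\rho)$ on all arms from that piece, and also on the $\beta$-arms from $A$. Joining points of $A$ through the second piece contradicts (\ref{osc}).

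(iii) Suppose the bound fails by $\eps\rho$ on a large set of pairs $(n,nv)$. In each $U_\alpha$-coset choose one point $nv$ with a nearly maximal set of partners $n$. These partners form a large set, which we may take to be uniform.

Along a chain in this set, an $\alpha$-step changes $\psi$ by at most $e^{\rho(\|\lambda'\|-\eps)+o(\rho)}$, since both values are that close to $\psi\Phi_x(p(nv))$. Any other step changes $\psi$ by exponentially less than $e^{\rho\|\lambda'\|}$, by (i). This contradicts (\ref{osc}).
\end{proof}

Let $\mathcal P$ be the set of $b$ in a fixed large ball of $\dd$ with $\hat\alpha(b)\le1$ for all primitive $\alpha$. Each of these inequalities defines a facet of $\mathcal P$.

\begin{proposition}\label{round}
Let $y$ be spread for the round weights. Typically there is a linear map $\chi_y:\dd\to V'^*$, from a fixed finite set, with
\[ \pi_0'(y(\exp\rho b))=\rho\chi_y(b)+o(\rho)\qquad(b\in\mathcal P). \]
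For any move $u$, typically $\chi_{yu}=\chi_y$. Statement (iii) of Lemma \ref{arms} also holds, with $\tau_y\alpha$ the ray of $\chi_y(b_\alpha)$.
\end{proposition}
\begin{proof}
Fix a small $\eta>0$. Suppose $|d|_D=O(\rho)$ and $\hat\alpha(d)\le(1-\eta)\rho$ for all primitive $\alpha$. Then $yd$ is spread for the balanced weights at scale $\eta\rho$. A unit net of such $d$ has polynomial size, so Lemma \ref{arms} applies at all its points at once. Arms from neighboring points are $o(\rho)$-close, so $\tau_{yd}$ is independent of $d$.

By Lemma \ref{LD}, $\pi_0'$ is constant up to $o(\rho)$ in the directions of $\ker\pi_0$. These directions and the $b_\alpha$ contain a basis of $\dd$. Approximate $\exp tb$ by a broken path in the basis directions, and let $\eta\to0$. This gives the formula, with $\chi_y=0$ on $\ker\pi_0$.

Let $u$ be a $\beta$-move. The affine functions describing $\pi_0'(y(\exp\rho b))$ and $\pi_0'(y(u\exp\rho b))$ agree on the $\beta$-facet of $\mathcal P$. If $\beta$ is pointed, both are invariant in the transverse direction $a$, so they are equal. If $\beta$ is balanced, take $d$ near the middle of that facet, with $\hat\beta(d)=(1-\eta)\rho$. Then $d^{-1}ud$ is a $\beta$-move at scale $\eta\rho$. By Lemma \ref{arms}(ii) the two functions agree at $d$ as well, so again they are equal.

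For the last statement, apply Lemma \ref{arms}(iii) at such a point $yd$ near the $\alpha$-facet. It gives $|\psi\Phi_y(u)-\psi(y(d))|\ge e^{\rho\|\lambda'\|-o(\rho)}$. Meanwhile $|\psi(y(d))|$ is exponentially smaller than this.
\end{proof}

\subsection{Comparing scales}
Call a probability measure on $X$ \emph{tame} if it is $K$-invariant and absolutely continuous with respect to $\mu$. No bound on the density is required. The group $G$ permutes the tame measures. A bound on $\nu(\mathcal E)$ for all tame $\nu$ is the same as an almost sure bound on the conditional probability of $\mathcal E$ given the $K$-invariant sets. Say that $f$ has \emph{uniform tails} if $\nu(|f|>n)\le Ce^{-cn}$ for all tame $\nu$.

Let $\alpha$ be primitive and balanced. Lemma \ref{arms}(i), applied to a point with law $\mu$, shows that $\alpha'$ is primitive. Let $\psi$ be its affine coordinate and $\lambda'_\alpha$ the weight of $\psi$. Let $Z_\alpha(x)$ be the logarithm of the median of $|\psi\Phi_x(u)-\psi\Phi_x(u^*)|$, for $u,u^*$ independent and uniform in the unit ball of $U_\alpha$.

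\begin{proposition}\label{zigzag}
The function $Z_\alpha$ has uniform tails. For $b\in\dd$,
\[ \lambda_\alpha'(x(\exp tb))+Z_\alpha(x\exp tb)-Z_\alpha(x)=t\lambda'_\alpha(\chi b)+o(t)\quad\text{in }L^\infty(\mu). \]
\end{proposition}
\begin{proof}
Let $x$ have a tame law. Choose $b_0\in\dd$ with $\pi(b_0)=\hat\alpha$, put $c=\exp(-b_0)$, and write $\lambda'=\lambda'_\alpha$. For primitive $\beta\ne\alpha$, let $v_{\beta,n}$ be independent and uniform in the image under $p$ of the unit ball of $U_\beta$, for round weights at scale $n$. Define
\[ g_{m}=uc^{m}\prod_{\beta\ne\alpha}v_{\beta,m},\qquad g_{n+1}=g_n\,c\prod_{\beta\ne\alpha}v_{\beta,n+1}\quad(n\ge m). \]
This sequence descends towards $u$ in the direction $\alpha$, while all other coordinates are resampled over growing ranges.

The law of $xg$ depends only on $gK$, and the root groups commute modulo $K$. Hence $xg_n$ is spread at scale $n$, as are the intermediate points of the products. By Proposition \ref{round}, outside an event of probability $Ce^{-cm}$, all these points have the same linear map $\chi_y$. As $n\to\infty$ this map equals $\pi_0'\chi$ with probability tending to $1$, by Lemma \ref{drift} and absolute continuity. So outside that event, it equals $\pi_0'\chi$ for every $n\ge m$.

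Put $z_n=\psi(x(g_n))-\psi\Phi_x(u^*)$ and $h_n=\lambda'(x(g_n))+n\|\lambda'\|$. By Proposition \ref{indep}(i), $\psi\Phi_x(u^*)=\psi\Phi_x(g_nu_n)$, where $u_n=c^{-n}u^{-1}u^*c^n$ is an $\alpha$-move. So Proposition \ref{round} gives, typically,
\[ |z_n|\ge e^{h_n-o(n)}. \]
Each factor $v_{\beta,n+1}$ is realized by a path that goes to the $\beta$-facet in the direction $\hat\beta\ne\hat\alpha$, and comes back. So for a fixed $\eta>0$, typically
\[ |z_{n+1}-z_n|\le e^{h_n-2\eta n}\le e^{-\eta n}|z_n| . \]
Also $z_n\to z=\psi\Phi_x(u)-\psi\Phi_x(u^*)$ in probability, because $\lambda'(x(g_n))\to-\infty$ while $\xi(xg_n)$ stays bounded in probability.

Thus for large $m$ we have $|z_m-z|\le|z|/4$, outside an event of probability $Ce^{-cm}$. This gives $|z|\ge e^{-Cm}$. Exchanging $u$ and $u^*$ gives a second point $g_m^*$, and $|z|\le2|\psi(x(g_m))-\psi(x(g_m^*))|\le e^{Cm}$. So $Z_\alpha$ has uniform tails.

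Now consider the cocycle $r_\alpha(x,g)=\lambda'_\alpha(x(g))+Z_\alpha(xg)-Z_\alpha(x)$. It vanishes on $M_\alpha$ by Proposition \ref{indep}(i), so it is a $K$-invariant function of $x$. There is a relation $\sum k_\alpha\lambda'_\alpha=0$ with all $k_\alpha>0$. Then $\sum k_\alpha r_\alpha(\cdot,g)$ is $K$-invariant and has uniform tails, so it is bounded independently of $g$. For $g\in U_\alpha$ only one term survives. Hence $r_\alpha$ is bounded on $E=U_\alpha M_\alpha$.

Finally, apply the first part with $m$ a large multiple of $t$, starting from $xc^{-m}$. It gives a random $g\in E$ such that $r_\alpha(xg,\exp tb)=t\lambda'_\alpha(\chi b)+o(t)$ with probability at least $1/2$. The same then holds for $r_\alpha(x,\exp tb)$, which differs by a bounded amount. This function is $K$-invariant and the tame law was arbitrary. So the estimate holds almost surely.
\end{proof}

\section{A boundary homeomorphism}
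\subsection{The pointed heights}
\begin{lemma}\label{pointed}
Let $\alpha'$ be a primitive pointed ray of $G'$. There are $\kappa,C>0$ such that, for all $x$ in the support of $\mu$,
\[ \alpha'(x(\exp Ta))\ge\kappa T-C\quad(T\ge0),\qquad|\alpha'(x(d))|\le C\log(2+|d|_D)\quad(d\in D\cap\ker\alpha). \]
Moreover, for every non-empty open $O\subset\bar U'_{\alpha'}$ there are a ball in $U_\alpha$ and $\theta>0$ such that almost every $\Phi_x$ sends a subset of that ball of measure $\theta$ into $O$.
\end{lemma}
\begin{proof}
Write $\bar\Phi_x:\bar U_\alpha\to\bar U'_{\alpha'}$ for the map induced by $\Phi_x$. If $u$ is uniform in the unit ball of $E$, then $xu$ is spread for $w=0$ at every scale. Apply Lemma \ref{LD} with $b=-a$. Outside an event of probability $Ce^{-cn}$, we get $\alpha'(x(u\exp(-ta)))\le-\kappa t$ for all $t\ge n$. So the $\bar U'_{\alpha'}$-coordinate of this path converges. For almost every $(x,u)$ the limit is $\bar\Phi_x(u)$. Hence, for almost every $x$,
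\begin{equation}\label{tail}
\|\bar\Phi_x(u)\|\le e^{Cn}\text{ outside a set of }u\text{ of measure }Ce^{-cn}.
\end{equation}
Given $O$, choose $h\in G'$ that maps a very large ball of $\bar U'_{\alpha'}$ into $O$. There is $g$ of bounded length with $x(g)$ at bounded distance from $h$. Applying (\ref{tail}) at $xg$ proves the last assertion.

Suppose that $g\equiv ud$ modulo $M_\alpha$, with $u\in U_\alpha$, $\alpha(d)=0$ and $\|u\|,|d|_D\le t^{O(1)}$. We claim that
\begin{equation}\label{wall}
\alpha'(x(g))\le C\log t .
\end{equation}
By what we just proved, $\psi\bar\Phi_{xg}$ takes values near $0$ and near $1$ on sets of definite measure in a fixed ball. The element $g$ carries these to sets of the same measure in a ball of radius $t^{O(1)}$. Apply (\ref{tail}) at $x\exp(sa)$, with $s$ a large multiple of $\log t$. It shows that $|\psi\bar\Phi_x|\le t^{O(1)}$ on that ball, outside a set of small measure. Since $\bar\Phi_x\circ g=x(g)\circ\bar\Phi_{xg}$, we get (\ref{wall}) almost surely. By continuity it holds on the support. Applying it also to $d^{-1}$ at $xd$ gives the second inequality of the lemma.

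Let $a'\in\dd'$ lift $\chi a$. Let $\gamma(t)$ be a Lipschitz path from $1$ with $x(\gamma(t))$ at bounded distance from $\exp ta'$. By (\ref{tame}) and (F4), for almost every $x$ the point $x(\exp ta)$ is $o(t)$-close to $\exp ta'$ along a subsequence. So $\alpha(\gamma(t))$ is unbounded above.

Let $t$ be the first time at which it reaches $T\alpha(a)$. Then $t\gtrsim T$. By (F3), $\gamma(t)=\exp(Ta)g$ with $g$ as in (\ref{wall}). So $\alpha'(x(\exp Ta))\ge t\alpha'(a')-C\log t$, which proves the first inequality.
\end{proof}

\begin{corollary}\label{gauge}
For some generic $b_*$, the function $N$ of (\ref{hyp}) has uniform tails. Hence so does $|\xi|$.
\end{corollary}
\begin{proof}
Take $b_*=b+Ma$ with $b$ generic and $M$ large. For balanced roots use Proposition \ref{zigzag}, noting that $\sup_j(|Z_\alpha(xc^j)|-\eps|j|)$ has uniform tails. By Lemma \ref{pointed}, primitive pointed roots increase along $\exp tb_*$ at a uniform rate $\gtrsim M$. Any other pointed root is a sum of primitive roots, at least one of them pointed. For large $M$ the pointed terms dominate. Now apply Lemma \ref{section}.
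\end{proof}

\subsection{Continuity}
\begin{definition}
A homeomorphism $\Phi:G/D\to G'/D'$ is \emph{admissible} if it maps $\alpha$-leaves to $\alpha'$-leaves, and there is a compact set $\K$ of homeomorphisms such that for each $g\in G$ we have $\Phi\circ g\in F(g)\K$ for some $F(g)\in G'$.
\end{definition}

The topology is that of locally uniform convergence. We call $F(g)$ a \emph{frame} at $g$. A \emph{limit} of $\Phi$ is a homeomorphism that is a limit of maps $h_n^{-1}\Phi g_n$. Limits are admissible, and we may assume that $\K$ consists of limits.

The group $G'/Z_\infty(G')$ acts properly on the open embeddings into $G'/D'$. Indeed, after bounded corrections, a sequence of its elements that converges on an open set to an open embedding lies in $D'$. There it acts linearly, so it is bounded by (F1).

\begin{theorem}\label{homeo}
There is an admissible $\Phi$ that conjugates the action of $K$ into that of $G'$, and induces a product of homeomorphisms $\prod\bar U_\alpha\to\prod\bar U'_{\alpha'}$.
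\end{theorem}
\begin{proof}
Put $\Psi_x(g)=\sigma(x,g)o$. In Steps 1 and 2, all estimates in probability are uniform over tame measures.

\head{Step 1: pairs of points.} By Corollary \ref{gauge}, $\sigma(x,g)$ is bounded in probability for $g$ in a compact set. A small element of a root group is the conjugate of a bounded one by a high power of $\exp(\pm b_*)$. So the corollary also shows that $\Psi_x(g)\to o$ in probability as $go\to o$.

Conversely, $\Psi_x(g)$ stays away from $o$ in probability when $g$ ranges over a compact set disjoint from $D$. Suppose not. By the exponential tails, we could find $x_j,g_j$ such that $\Psi_{x_j}(g_j)$ is within $e^{-j^2}$ of $o$, and such that $|\xi|\le\sqrt j$ at $x_jd$ and $x_jg_jd$ for all $d$ in a unit net of $\{|d|_D\le j^{3/2}\}$.

Then $x_j(d)$ and $x_j(g_jd)$ are within $o(j)$ of elements of $D'$ of intrinsic length $e^{o(j)}$. Distances between such elements are comparable to their distances in $G'/E'$, up to $o(j)$. After rescaling by $j$, the maps $d\mapsto x_j(g_jd)$ converge to a bilipschitz embedding of the asymptotic cone of $G/E$ in that of $G'/E'$.

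These cones are homeomorphic to Euclidean spaces of equal dimension \cite{Co1}, so the embedding is onto. Hence both points $\exp(\pm jb_*)$ are within $o(j)$ of $g_jD$. But by (F2), one of them is at distance $\gtrsim j$ from $g_jD$. This is a contradiction.

\head{Step 2: good points.} For each primitive $\alpha'$, fix a large ball $B_\alpha\subset U_\alpha$. Call $x$ \emph{good} if for each such $\alpha'$:
\begin{itemize}
\item[(a)] $\|\varphi_x\|\le C$ on a proportion $1-\theta$ of $B_\alpha$;
\item[(b)] no subset of $B_\alpha$ of proportion $1-2\theta$ is sent by $\varphi_x$ to within $1/C$ of a hyperplane in the abelianization of $\bar U'_{\alpha'}$.
\end{itemize}
For small $\theta$ and large $C$, $x$ is good with probability at least $3/4$. Property (a) follows from Step 1. For pointed $\alpha$, property (b) follows from Lemma \ref{pointed} and Corollary \ref{gauge}.

For balanced $\alpha$, fix a small $\eps$ and then a large $t$. By Proposition \ref{zigzag} and Corollary \ref{gauge}, (\ref{count}) holds for most $x$ and $u$. Since $s'_{\alpha'}\chi=s_\alpha$, a bounded set very close to a hyperplane is covered by fewer cells than (\ref{cells}) allows. This gives (b).

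\head{Step 3: removing the exceptions.} Let $k\in K$. By Proposition \ref{indep}(ii), $\Psi_{xk}=d'\Psi_x$ for some $d'\in D'$, so $\varphi_{xk}$ is the conjugate of $\varphi_x$ by $d'$. Suppose that $x$ and $xk$ are both good. Then $\Ad d'$ is bounded on a bounded set of vectors that uniformly spans the abelianization of $E'$. So it is bounded on the whole Lie algebra of $E'$, and so is its inverse.

Fix $g_1,g_2$. For almost every good $x$, some $xk$ is good and satisfies the estimates of Step 1 for this pair, because that event has positive conditional probability. So $\Psi_x$ satisfies them too, with uniform constants. By Fubini's theorem, for almost every good $x$, $\Psi_x$ agrees almost everywhere with a member of a fixed compact set $\K$ of continuous injections $G/D\to G'/D'$.

By symmetry the two spaces have equal dimension, so these maps are open embeddings. Almost every $xg$ has a good $K$-translate. So for a typical $\Phi=\Psi_x$, we have $\Phi g\in G'\K$ for almost all $g$. By properness, this holds for all $g$. Lemma \ref{rays} and Proposition \ref{indep} pass to $\Phi$ by continuity. Corresponding leaves have equal dimension, since the sums of these dimensions agree.

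\head{Step 4: surjectivity.} Let $\Psi\in\K$ be a limit of maps $h^{-1}\Phi g$. We show that it maps each leaf onto a leaf. It suffices to treat the leaf through $o$, assuming $\Psi(o)=o$. Let $\varphi:U_\alpha\to U'_{\alpha'}$ be the induced map.

Choose a ball $B$ and $c\in D$ such that $cBc^{-1}$ contains a neighborhood of $\bar B$. By compactness of $\K$, the volume of $\varphi(c^jBc^{-j})$ grows by a definite factor at each step. So the frames $F(c^j)\in D'$, whose increments are bounded modulo the hypercenter, have $\alpha'(F(c^j))\gtrsim j$. The set $\varphi(c^jBc^{-j})$ contains the conjugate of a fixed ball by $F(c^j)$. Hence $\varphi$ is onto, and so is $\Psi$.

Finally, $\Phi$ embeds each $K$-orbit as a closed subset of a $K'$-orbit, by Proposition \ref{indep}(i). The dimensions agree by symmetry, so orbits go onto orbits. This gives the product of homeomorphisms.
\end{proof}

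\section{From the homeomorphism to an isomorphism}
Dividing by the hypercenters does not change $G/D$ or $G'/D'$. So from now on $G$ and $G'$ have trivial center and act faithfully.

By properness, the frames $F:G\to G'$ of an admissible map form a coarse embedding. By Lemma \ref{packing} and symmetry, $\dim G=\dim G'$ and $F$ is coarsely onto. So the inverse of an admissible map is admissible.

\subsection{Linear heights}
\begin{proposition}\label{heights}
The map in Theorem \ref{homeo} can be chosen so that $\pi'F=\chi_1\pi+O(1)$, for a linear isomorphism $\chi_1:W\to W'$.
\end{proposition}
\begin{proof}
It suffices to make $\alpha'F$ a positive multiple of $\alpha$ up to bounded error, for each primitive $\alpha$. This property passes to limits, so we can treat the rays one at a time.

Let $\varphi:U\to U'$ be the homeomorphism induced on $U=\bar U_\alpha$. Let $m$ be the pullback of Haar measure, and $B\subset U$ the unit ball. Normalize $\alpha$ and $\alpha'$ to be the lowest roots of $U$ and $U'$, and write the sums of their roots as $q\alpha$ and $q'\alpha'$. Then
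\[ m(gB)\asymp e^{q'\alpha'(F(g))}. \]
Call $\alpha$ \emph{isolated} if it is not in the span of the other rays.

\head{Step 1: $\alpha$ is isolated and $\dim U\ge2$.} Passing to the inverse if necessary, assume $q\ge q'$. Note that $q'>1$. Let $y^t$ be generated by a $D$-eigenvector of root $\alpha$.

Take a $D'$-invariant flag of normal subgroups of $U'$, and the smallest term that contains all increments $\varphi(u)^{-1}\varphi(uy^t)$. Let $\ell$ be the projection of that term to its one-dimensional quotient. It is additive on increments, and its weight is at least $\alpha'$. For some $t$ it is non-zero on the increments from an open set of $u$.

Take $b\in\dd$ with $\alpha(b)=1$, and put $J_s(u)=e^{qs}m(u\exp(-sb)B)$. The value of $\ell$ on the increment from $u$ over a time $e^{-s}$ is $O((e^{-qs}J_s(u))^{1/q'})$. Subdividing and integrating in $u$ over a bounded set, we get
\[ \int J_s^{1/q'}\gtrsim e^{s(q/q'-1)}\ge1 . \]
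The $J_s$ are bounded in $L^1$ on that set, so the $J_s^{1/q'}$ are uniformly integrable. Hence $J_s$ does not tend to zero almost everywhere. So $m$ has a Lebesgue point $u$ of positive density. In a limit along $g=u\exp(-sb)$, the measure $m$ becomes a Haar measure, as required.

\head{Step 2: $\alpha$ is isolated and $\dim U=1$.} Here $U_\alpha=U$ is a direct factor of $E$. So $\Phi$ is the product of $\varphi$ and a map in the remaining coordinates. The measure $m$ is doubling.

Choose nested dyadic intervals by taking the denser half when the current density is below $1$, and the other half otherwise. The densities stay between two positive constants. In a limit at the common point of these intervals, $m([-t,t])\asymp t$ for all $t>0$.

Assume $\varphi(0)=0$. Then $\alpha'(F(g))=\alpha(g)+O(1)$ for $g\in M_\alpha D$. Now replace $\varphi$ by a linear isomorphism $L$. The new map is admissible, with frames $L(u)F(g)$ at $ug$, for $u\in U_\alpha$ and $g\in M_\alpha D$. Its other properties are unchanged.

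\head{Step 3: $\alpha$ is not isolated.} For primitive $\beta$, the height $\beta'F$ has bounded oscillation on cosets of $M_\beta$, by the volume formula above.

For any ray $\beta\ne\pm\alpha$, it has bounded oscillation on cosets of $U_\alpha$. To see this, let $\Psi$ be a limit fixing $o$. Choose $b$ with $\beta(b)=0<\alpha(b)$, and let $U^+$ be the product of the root groups that are positive on $b$. For $v\in U_\alpha$ and $u\in U_\beta$ we have $vu\in uU^+$, so $\Psi(vuo)\in U'^+\Psi(uo)$. Thus if $\Psi(vo)=v'o$ with $v'\in U'_{\alpha'}$, then $\Psi(vuo)=v'\Psi(uo)$. Comparing volumes in $U'_{\beta'}$ bounds $\beta'(F(v))$.

Now $\alpha$ is a linear combination of rays $\beta\neq\alpha$ of these two kinds. This is clear if $-\alpha$ is not a ray. If it is one, then $\alpha$ is balanced, so it lies in the span of the other primitive rays.

Hence $\alpha'F$ has bounded oscillation on cosets of $E$. So all left translates of $dB$ by elements of $U$ have comparable $m$-measure. Averaging over a F\o lner sequence in $U$ shows that $m(dB)\asymp e^{q\alpha(d)}$, uniformly in $d\in D$.
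\end{proof}

Identify $W$ with $W'$ by $\chi_1$. Let $N$ be a connected normal subgroup of $G$ with $K\subset N\subset E$. Say that an admissible $\Phi$ is \emph{$N$-equivariant} if:
\begin{itemize}
\item $\pi'F=\pi+O(1)$;
\item $\Phi n=L(n)\Phi$ for an injective homomorphism $L:N\to G'$;
\item $N'=L(N)$ is normal, $N'D'\supset K'$, and the induced map $\bar\Phi$ on $G/ND=\prod U_\alpha/(U_\alpha\cap N)$ is a product.
\end{itemize}
Limits of $\Phi$ are again $N$-equivariant. In particular, the maps $\Ad F(g)^{-1}\circ L\circ\Ad g$ lie in a compact set of injective homomorphisms. This has two consequences.

First, normality of $N'$ is automatic. Indeed, $F$ is coarsely onto and has linear heights. So after twisting by a character, $G'$ has a bounded orbit through the top exterior power of $\nn'$. As all eigenvalues are real, that vector is fixed. Thus Proposition \ref{heights} provides a $K$-equivariant map.

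Second, if $\Phi(o)=o$, the frames along $D$ can be taken in $D'$. Comparing growth rates shows that $L$ is \emph{graded}: it maps each weight space of $\nn$, including the one of weight zero, to the corresponding weight space.

\subsection{One more direction in the quotient}
\begin{lemma}\label{line}
Let $\Phi$ be $N$-equivariant, and suppose $U=U_\alpha/(U_\alpha\cap N)$ is non-trivial. After passing to a limit, the induced map $\varphi:U\to U'$ satisfies $\varphi(z^tu)=z'^t\varphi(u)$ for one-parameter subgroups $z^t,z'^t$, where $\{z^t\}$ is central in $U$ and normalized by $D$.
\end{lemma}
\begin{proof}
Put $\Delta(u,v)=\varphi(u)^{-1}\varphi(uv)$. For each $u$ and each $d\in D$, there is $d'\in D'$ of the same height such that the map
\[ v\mapsto d'^{-1}\Delta(u,dvd^{-1})d' \]
lies in a fixed compact set of homeomorphisms. Since $\Phi^{-1}$ is admissible, we may prescribe $d'$ instead of $d$. The unipotent part of $d'$ on $U'$ is polynomially bounded in $|d|+\log(2+\|u\|)$, because $F$ is coarsely Lipschitz. In particular, for bounded $v$,
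\begin{equation}\label{holder}
\|\Delta(u,v)\|\le C\,(\log(2+\|u\|))^C\,\|v\|^\kappa .
\end{equation}

Let $y^t$ be generated by a $D$-eigenvector whose root $\lambda$ is lowest in $U$. The components of $\Delta(u,y^t)$ of root higher than $\lambda$ are $o(t)$ as $t\to0$, locally uniformly in $u$. Since $\varphi$ is injective, $U'$ has a root at most $\lambda$. By the same argument for $\varphi^{-1}$, the lowest root of $U'$ is $\lambda$.

Let $\ell$ be the homomorphism from $U'$ onto its lowest root space. For $\lambda(d')\le0$ and $|t|\le e^{\lambda(d')}$, the vector $\Ad(d')^{-1}\ell\Delta(u,y^t)$ is uniformly bounded. Summing over a subdivision, $e^{\lambda(d')}\Ad(d')^{-1}\ell\Delta(u,y^t)$ is bounded for $|t|\le1$. This is a polynomial in $d'$ that is bounded on a half-space, so it is constant.

Hence the curves $t\mapsto\varphi(uy^t)$ are uniformly Lipschitz, and their left derivatives are $D'$-eigenvectors of root $\lambda$. Rescale at a Lebesgue point of this derivative and pass to a limit. Then $t\mapsto\Delta(u,y^t)$ is a homomorphism for every $u$. Call a $D$-eigenvector with this property \emph{straight}.

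Suppose $Y$ is straight and not central. Take $k$ maximal with $(\operatorname{ad}Y)^k\ne0$, and an eigenvector $Y_1$ in its image. Then $[Y,Y_1]=0$. Put $\delta_s(u)=\Delta(u,\exp sY_1)$. We have
\[ \delta_s(u\exp tY)=\Delta(u,\exp tY)^{-1}\,\delta_s(u)\,\Delta(u\exp sY_1,\exp tY). \]
This is a polynomial in $t$, so it is constant by (\ref{holder}). By (\ref{holder}) again, Lemma \ref{shear} applies to $\delta_s$. So $\delta_s$ is invariant under the normal closure of $\exp\R Y$, which contains $\exp\R Y_1$. Hence $Y_1$ is straight.

Repeating this, we reach a straight central vector. Let $z^t$ be its one-parameter subgroup, and assume $\varphi(1)=1$. Then $\Delta(z^t,u)=\varphi(z^t)^{-1}\varphi(u)\Delta(u,z^t)$ is polynomial in $t$, so it is constant by (\ref{holder}). This is the assertion.
\end{proof}

\subsection{Averaging}
\begin{proposition}\label{average}
If there is an $N$-equivariant map and $N\ne E$, then there is an $N_1$-equivariant map with $N_1\supsetneq N$.
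\end{proposition}
\begin{proof}
Take $\Phi$, $z^t$ and $z'^t$ from Lemma \ref{line}, and lift the two subgroups to $U_\alpha$ and $U'_{\alpha'}$. Then $N_1=N\{z^t\}$ is normal in $G$, and $\bar\Phi z^t=z'^t\bar\Phi$.

Let $S_0$ be the kernel of the action of $G'$ on $G'/N'D'$. Let $S$ be the centralizer of $N'$ in $S_0$, and $A$ the center of $N'$. Then $S$ is normal and lies in the nilradical. Also $S\subset AD'$ and $[S,E']\subset A$. The group $G'/S$ embeds as a closed subgroup of $G'/S_0\times GL(\nn')$. Therefore:
\begin{itemize}
\item[$(*)$] If the pairs $(\bar\Psi,L)$ attached to two maps $\Psi$ and $h\Psi$ both lie in a given compact set, then $h$ is bounded modulo $S$.
\end{itemize}

\head{A flow.} Consider the group of pairs $(z^t,h)$, with $h$ in the nilradical and $h\in z'^tS_0$. It acts unipotently on $\operatorname{Hom}(\nn,\nn')$. The frames $F(z^t)$ can be chosen so that $(z^t,F(z^t))$ lies in this group, and the inverses of these pairs move $L$ within a bounded set. By Lemma \ref{closed}, the stabilizer of $L$ contains a one-parameter subgroup $(z^t,z_1^t)$. So the maps
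\[ \Phi_t=z_1^{-t}\,\Phi\,z^t \]
all have the same $L$ and the same $\bar\Phi$.

We claim that they agree modulo $A$. Let $\Phi(go)=ho$ and $\Phi_t(go)=hno$, with $n\in N'$. The maps $h^{-1}\Phi g$ and $(hn)^{-1}\Phi_tg$ fix $o$, so their homomorphisms are graded. These homomorphisms differ by $\Ad n$, so $\Ad n$ preserves the weight spaces of $\nn'$.

The subgroup of $N'$ with this property is connected and normalized by $D'$, so its Lie algebra is graded. Its components of non-zero weight must centralize $\nn'$. Thus $n\in AD'$, which proves the claim.

\head{A fixed point.} The projection $G'/D'\to G'/AD'$ is an affine bundle, on which $G'$ acts affinely. Consider the continuous maps $G/D\to G'/D'$ that send leaves into leaves, are equivariant for $L$, and agree with $\Phi$ modulo $A$. They form a closed affine subspace $\mathcal A$ of a Fr\'echet space of sections.

The group $S$ acts on $\mathcal A$ by a finite-dimensional space of translations. The flow $\Psi\mapsto z_1^{-t}\Psi z^t$ acts affinely on $\mathcal A/S$. By $(*)$, the orbit of $\Phi$ in $\mathcal A/S$ is relatively compact. By the Markov--Kakutani theorem, its closed convex hull contains a fixed point $\Psi$. Thus $\Psi z^t\in G'\Psi$ for all $t$.

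\head{Admissibility.} Each element of $\mathcal A$ covers the homeomorphism $\bar\Phi$. It maps each $N$-orbit equivariantly onto an $N'$-orbit, which is simply connected and of the same dimension. So it is a homeomorphism.

By $(*)$, there is a compact set $\K_1$ with $F(g)^{-1}\Phi_tg\in S\K_1$ for all $g$ and $t$. Hence $F(g)^{-1}\Psi g\in S\K_2$. Here $\K_2$ is the set of barycenters of those probability measures on $\K_1$ that are carried by maps with a common homomorphism and a common reduction modulo $A$.

The set $\K_2$ is compact, and it consists of homeomorphisms for the reason just given. So $\Psi$ is admissible, with frames in $F(g)S$. These have the same heights as before. Therefore $\Psi$ is $N_1$-equivariant.
\end{proof}

\begin{theorem}\label{main}
If completely solvable Lie groups $G$ and $G'$ are quasi-isometric, then $G/Z_\infty(G)\cong G'/Z_\infty(G')$.
\end{theorem}
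\begin{proof}
If $G$ has no roots, then neither does $G'$, by Lemma \ref{rays}, and both quotients are trivial. Otherwise divide by the hypercenters as above. Theorem \ref{homeo} and Propositions \ref{heights} and \ref{average} give an $E$-equivariant map $\Phi$. We may assume that $\Phi(o)=o$. Then $L:E\to E'$ is a graded isomorphism, and $\Phi(no)=L(n)o$.

The group of pairs $(d,d')\in D\times D'$ of equal height acts unipotently on the graded linear maps between the Lie algebras of $E$ and $E'$. For each $d$, the frames give a $d'$ such that $\Ad d'^{-1}\circ L\circ\Ad d$ lies in a fixed bounded set. By Lemma \ref{closed}, the stabilizer of $L$ projects onto a cocompact connected subgroup of $D$, hence onto $D$.

So for each $d$ there is $d'$ with $\Phi d=d'\Phi$. Conjugation by $\Phi$ is therefore an injective continuous homomorphism $G\to G'$. The dimensions are equal, so it is an isomorphism.
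\end{proof}

\begin{thebibliography}{EFW}
\bibitem[BR]{BR} M. Bourdon, B. R\'emy. Preprint on the de Rham $L^p$-cohomology of higher rank spaces and groups, 2023.
\bibitem[Ch]{Ch} M. Christ. A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral. Colloq. Math. 60/61 (1990).
\bibitem[Co1]{Co1} Y. Cornulier. Dimension of asymptotic cones of Lie groups. J. Topol. 1 (2008).
\bibitem[Co2]{Co2} Y. Cornulier. On the quasi-isometric classification of locally compact groups. In \emph{New directions in locally compact groups}, Cambridge, 2018. arXiv:1212.2229.
\bibitem[DK]{DK} C. Dru\c tu, M. Kapovich. \emph{Geometric group theory}. Amer. Math. Soc., 2018.
\bibitem[EFW]{EFW} A. Eskin, D. Fisher, K. Whyte. Coarse differentiation of quasi-isometries I, II. Ann. of Math. 176 (2012), 177 (2013).
\bibitem[Fe]{Fe} T. Ferragut. Geometric rigidity of quasi-isometries in horospherical products. arXiv:2211.04093.
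\bibitem[GP]{GP} I. Grayevsky, G. Pallier. Sublinear bilipschitz equivalence and the quasiisometric classification of solvable Lie groups. J. London Math. Soc. 113 (2026).
\bibitem[KL]{KL} B. Kleiner, B. Leeb. Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings. Publ. Math. IH\'ES 86 (1997).
\bibitem[LX]{LX} E. Le Donne, X. Xie. Rigidity of fiber-preserving quasisymmetric maps. Rev. Mat. Iberoam. 32 (2016).
\bibitem[OA]{OA} OpenAI. Quasi-isometric recognition of virtually polycyclic groups. Preprint, September 2026, github.com/openai/math.
\bibitem[Os]{Os} D. Osin. Exponential radicals of solvable Lie groups. J. Algebra 248 (2002).
\bibitem[Pa]{Pa} P. Pansu. Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative. Ann. Acad. Sci. Fenn. 14 (1989).
\bibitem[Pe]{Pe} I. Peng. Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II. Geom. Topol. 15 (2011).
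\bibitem[Ro]{Ro} M. Rosenlicht. On quotient varieties and the affine embedding of certain homogeneous spaces. Trans. Amer. Math. Soc. 101 (1961).
\bibitem[Xie]{Xie} X. Xie. Large scale geometry of negatively curved $\R^n\rtimes\R$. Geom. Topol. 18 (2014).
\end{thebibliography}
\end{document}
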